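\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\br}{\mathbf r}
\newcommand{\lc}{\mathsf l}
\newcommand{\rc}{\mathsf r}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aug}{Aug}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}

\title[Link homology and Legendrian representation varieties]{Khovanov--Rozansky homology and the representation varieties of Legendrian links}
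\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be any Legendrian link in $\mathbb R^3$. We prove that the weight-graded equivariant cohomology of the variety of $2$-graded representations of its Chekanov--Eliashberg algebra is the colored triply graded Khovanov--Rozansky homology of $\Lambda$, in the $a$-degree given by the Thurston--Bennequin framing. This categorifies the theorems of Rutherford, Henry--Rutherford and Leverson--Rutherford. It follows that the mixed Poincar\'e polynomial of the $2$-graded augmentation variety of a knot is, up to a shift, an invariant of the smooth framed knot. It also follows that every Legendrian knot with $\tb=2g_4-1$ has an augmentation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Previous results}
Let $\Lambda$ be an oriented Legendrian link in the standard contact $\mathbb R^3$. Rutherford \cite{Ru} proved that the coefficient of $a^{-\tb(\Lambda)}$ in the unreduced HOMFLY-PT polynomial counts $2$-graded normal rulings. By Henry and Rutherford \cite{HR}, it therefore counts $2$-graded augmentations of the Chekanov--Eliashberg DGA over finite fields. Leverson and Rutherford \cite{LR} showed that the corresponding coefficient of the $r$-colored polynomial counts $r$-dimensional representations. They asked for a more direct connection between the DGA and quantum invariants.

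Both sides of these identities are Euler characteristics. One comes from the cohomology of a variety, and the other from Khovanov--Rozansky homology \cite{KR,Kh,MSV,WW}. The homology groups themselves have been identified for links built from positive braids.
\begin{itemize}
\item Shende, Treumann and Zaslow \cite{STZ}, using \cite{WW}, obtained the colored homology of a positive braid closure from a weight spectral sequence attached to a moduli space of sheaves on the cylinder.
\item Galashin and Lam \cite{GL} identified the extreme $a$-degree for Richardson links with the cohomology of open Richardson varieties.
\item Trinh \cite{Tr} proved such an identification for positive braid closures. See Casals, Gorsky, Gorsky and Simental \cite{CGGS} for a positive braid times a negative half twist.
\end{itemize}
In these cases the variety is read off from a braid that also computes the link homology. A general front has crossings between oppositely oriented strands and gives no such braid, and its augmentation variety can be singular or reducible. To our knowledge only the equality of Euler characteristics was known in general. We identify the homology groups for all Legendrian links and all ranks.

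\subsection{The main theorem}
Put the front of $\Lambda$ in plat position, with $n$ left cusps and $n$ right cusps. Give a strand the sign $+$ if it is oriented to the right, and $-$ otherwise. A crossing is \emph{even} if its strands have the same sign, and \emph{odd} otherwise. This is the $\Z/2$-grading of the DGA, in which right cusps are odd. Put a base point at each right cusp. The base points cut $\Lambda$ into $n$ pieces, each containing one left cusp.

A coloring $\br$ assigns a positive integer to each component. Let $r_i$ be the color of the $i$-th piece. A \emph{$2$-graded representation of rank $\br$} assigns
\begin{itemize}
\item a complex $r\times r'$ matrix to each even crossing whose over- and understrand have colors $r$ and $r'$,
\item an invertible matrix to each base point, and
\item zero to each odd generator,
\end{itemize}
so that the differential of every generator is sent to zero. These representations form an affine variety $\Rep_\br(\Lambda)$, on which $G=\prod_{i=1}^n GL_{r_i}(\C)$ acts by change of basis. Put
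\[
\nu=\sum_{i=1}^n r_i,\qquad \mu=\sum_{\text{even crossings}} rr'.
\]

For a $G$-variety $X$, let $H^i_{G,c}(X)=H^i_c(S\times^GX;\Q)$, where $S$ is a product of Stiefel varieties of large dimension. Using Deligne's weight filtration, put
\[
P_G(X)=\sum_{i,w}\dim\gr^W_wH^i_{G,c}(X)\;q^w\,t^{i-w}.
\]
We omit $G$ when it is trivial.

Let $\cH_s(L)$ be one $a$-degree of the unreduced triply graded homology of a link $L$, over $\Q$. It is bigraded, and we write $\cP(\cdot)$ for Poincar\'e series in $q,t$. Section~\ref{s:kr} fixes the gradings. At $t=-1$ one gets the coefficient of $a^{-s}$ in the HOMFLY-PT polynomial, normalized so that the unknot has value $(a-a^{-1})/(q-q^{-1})$. For Legendrian $\Lambda$ we have $\cH_s(\Lambda)=0$ when $s<\tb(\Lambda)$; see \cite{Wu1} or Lemma~\ref{l:bound}.

For colors, let $\Lambda^\br$ be the cable in which a component of color $r$ is replaced by $r$ vertical translates. Insert once in each cabled component the Soergel bimodule $B_{w_0}$ of the longest element of $S_r$. By fork sliding (see \cite{HRW}), the resulting homology consists of $\prod[r]!$ copies of the colored homology of \cite{MSV,WW}. Here $[r]=(q^r-q^{-r})/(q-q^{-1})$, and the product is over components. We use this to normalize the gradings of colored homology. Let $\cH^\br(\Lambda)$ be its part with $s=\tb(\Lambda^\br)$. This depends only on the smooth colored link with its Thurston--Bennequin framing. When all colors are $1$ it is $\cH_{\tb(\Lambda)}(\Lambda)$.

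\begin{theorem}\label{t:main}
For every oriented Legendrian link $\Lambda$ and every coloring $\br$,
\[
\cP\big(\cH^\br(\Lambda)\big)=q^{\nu-\mu}\,t^{-\nu}\,P_G\big(\Rep_\br(\Lambda)\big).
\]
That is, up to this explicit regrading, $\cH^\br(\Lambda)\cong\gr^WH^*_{G,c}(\Rep_\br(\Lambda))$ as bigraded vector spaces.
\end{theorem}

The formula of \cite{LR} corresponds to $t=-1$, with $q^2$ the order of the finite field.

\subsection{Consequences}
For a knot $K$, let $\Rep_r(K)$ be the variety defined with a single base point, and let $\Aug(K)=\Rep_1(K)$. For a plat front with $c$ even crossings, put $\delta=c-n+1$. Write $\overline\cH_s$ for reduced homology, normalized by $\cH(K)\cong\overline\cH(K)\otimes\cH(\text{unknot})$.

\begin{corollary}[Topological invariance]\label{c:top}
For every Legendrian knot $K$,
\[
\cP(\cH^r(K))=q^{\,r-r^2\delta}\,t^{-r}P_{GL_r}(\Rep_r(K)),\qquad
\cP(\overline\cH_{\tb(K)+1}(K))=q^{-\delta}P(\Aug(K)).
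\]
So, up to a power of $q$, the series $P_{GL_r}(\Rep_r(K))$ and $P(\Aug(K))$ depend only on $\tb(K)$ and the smooth knot type.
\end{corollary}

For example, the right-handed trefoil with $\tb=1$ has $\Aug(K)\cong\{x+z+xyz=1\}$ and $\delta=2$. Both sides of the second formula equal $q^2+q^{-2}t^2$.

\begin{corollary}[Curious Poincar\'e duality]\label{c:dual}
For every Legendrian knot and all $i,j$,
\[
\dim\gr^W_{\delta-j}H^i_c(\Aug(K))=\dim\gr^W_{\delta+j}H^{i+j}_c(\Aug(K)).
\]
\end{corollary}

\begin{corollary}[Existence of representations]\label{c:exist}
\leavevmode
\begin{enumerate}
\item $\Lambda$ has a $2$-graded representation of rank $\br$ if and only if $\cH^\br(\Lambda)\ne0$. In particular, $\tb(\Lambda)$ attains the bound given by HOMFLY-PT homology if and only if it attains the bound given by the HOMFLY-PT polynomial.
\item Let $K$ be a Legendrian knot with $\tb(K)=2g_4(K)-1$, where $g_4$ is the smooth slice genus. Then $K$ has a $2$-graded augmentation and a $2$-graded normal ruling.
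\end{enumerate}
\end{corollary}

An orientable exact Lagrangian filling implies both the hypothesis \cite{Cha} and the conclusion \cite{EHK} of (2). Here no filling is needed. For instance, every smoothly slice Legendrian knot with $\tb=-1$ has an augmentation.

\subsection{Outline}
Resolving only the even crossings gives a cube of singular links. On the geometric side there is a cube of projective varieties of flags in a $2$-periodic complex. We show that at each vertex the two theories give the same cyclic module over a polynomial ring. Exact triangles bound the link homology from above (Section~\ref{s:fronts}). For the lower bound we change half of the odd crossings. This turns the singular link into a closed $n$-braid, which carries an explicit class (Lemma~\ref{l:class}). The image of this class generates a submodule that already attains the upper bound.

\section{Homology of singular links}\label{s:kr}

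Let $R=\Q[x_1,\dots,x_N]$ with $\deg x_i=2$. The symbols $q$ and $t$ shift internal and cohomological degree up by one. Put $B_i=q^{-1}R\otimes_{R^{s_i}}R$ and
\[
C(\theta_i)=B_i,\qquad C(\sigma_i)=[B_i\to q^{-1}R],\qquad C(\sigma_i^{-1})=[qR\to B_i],
\]
with $B_i$ in cohomological degree $0$. The composite $qR\to B_i\to q^{-1}R$ is multiplication by $x_i-x_{i+1}$.

A \emph{singular braid} $\beta$ is a word in the $\sigma_i^{\pm1}$ and $\theta_i$, and $C(\beta)$ is the corresponding tensor product over $R$. Its closure is an oriented singular link, in which each $\theta_i$ is a transverse double point, called a \emph{vertex}. Vertices count zero in exponent sums and writhes. If $\beta$ has exponent sum $e$, put
\[
\cH_s(\beta)=q^{N+2j}\,t^{\,j-N}H^*\big(\HH^j(C(\beta))\big),\qquad j=\tfrac12(s-e+N).
\]
Here $\HH^j=\operatorname{Ext}^j_{R\otimes R}(R,-)$ is applied termwise, and the group is zero unless $j\in\Z_{\ge0}$. It is finite dimensional in each $q$-degree. The unknot has homology only for $s=\pm1$, and its $\cH_{-1}$ is $qt^{-1}\Q[x]$.

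The \emph{edges} of a singular link are the components of the complement of its vertices. The \emph{edge ring} $E$ is the polynomial ring over $\Q$ with one variable of degree $2$ for each edge. A point on a strand of $\beta$ gives an endomorphism of $C(\beta)$, by multiplication by the variable at that point. Sliding the point through a crossing changes this endomorphism by a homotopy. So $E$ acts on $\cH_s(\beta)$.

Every singular link is a closed singular braid \cite{Bir}. Hence, when we modify a link at finitely many crossings or vertices, we may use one braid in which all these sites are letters. We need three standard facts.

\smallskip\noindent\textbf{(K1) Invariance.}
\emph{The underlying directed graph, together with the bigraded $E$-module $\cH_s$, is an isotopy invariant of the singular link, up to isomorphism.}

Indeed, by \cite{Gem} two braid presentations differ by the relations of the singular braid monoid, cyclic permutations and stabilizations. The relations lift to homotopy equivalences of complexes of bimodules. For those involving $\theta_i$, these are the fork-slide and twist equivalences; see \cite{HRW}. Cyclic permutation is the trace property of $\HH$. For stabilization there are equivalences \cite{KR,Kh}
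\[
\HH^j(C(\beta\sigma_N))\simeq tq^{-1}\HH^j(C(\beta)),\qquad
\HH^{j+1}(C(\beta\sigma_N^{-1}))\simeq q^{-3}\HH^j(C(\beta)).
\]
Each equivalence commutes with multiplication by the variables outside the region of the move, and every edge leaves that region.

\smallskip\noindent\textbf{(K2) Exact triangles.}
Let $L_+,L_-,L_0,L_\theta$ have a positive crossing, a negative crossing, the oriented smoothing and a vertex at one site. By the definition of $C(\sigma_i^{\pm1})$ there are long exact sequences
\begin{align}
\cdots\to\cH_{s+1}(L_+)\to\cH_s(L_\theta)\to q^{-1}\cH_s(L_0)\to\cdots,\label{e:T1}\\
\cdots\to q\,\cH_s(L_0)\to\cH_s(L_\theta)\to\cH_{s-1}(L_-)\to\cdots.\label{e:T2}
\end{align}
The maps into and out of $\cH_s(L_\theta)$ preserve both gradings and are linear over the edge ring of $L_\theta$. We call $\cH_s(L_\theta)\to q^{-1}\cH_s(L_0)$ the \emph{smoothing map}. We call the composite $\cH_{s+1}(L_+)\to\cH_{s-1}(L_-)$ the \emph{crossing change map}. It is an isomorphism if $\cH_s(L_0)=0$.

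\smallskip\noindent\textbf{(K3) Kernels.}
\emph{The kernel of either map is killed by the difference of two edge variables, one from each of the two strands of the target link at the site.}

For the smoothing map, the kernel is the image of $\cH_{s+1}(L_+)$, on which opposite edges at the vertex act equally. For the crossing change map, the cone of $C(\sigma_i)\to C(\sigma_i^{-1})$ is homotopy equivalent to the cone of $x_i-x_{i+1}\colon qR\to q^{-1}R$. On this cone $x_i-x_{i+1}$ is null-homotopic.

\smallskip
A \emph{state} $p$ of a singular link pairs the incoming edges with the outgoing edges at each vertex. So at each vertex one either smooths or passes straight through. This divides the edges into closed components. Let $\fp_p\subset E$ be the prime ideal generated by the differences of edges on the same component.

\begin{lemma}\label{l:class}
Let $Y$ be a singular braid on $n$ strands with exponent sum $e$ and $c$ vertices. There is a class $u\in\cH_{e-n}(Y)$ of degree $q^{n^2+e-c}t^{-n}$ such that $\Ann_E(u)\subset\fp_p$ for every state $p$ with $n$ components.
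\end{lemma}

The construction is suggested by the transverse class of \cite{Wu1} and by Serre duality \cite{GHMN}.

\begin{proof}
Let $\Omega$ be the positive half twist, of length $\ell=\binom n2$. Up to the shift $q^nt^{-n}$, the group $\cH_{e-n}(Y)$ consists of homotopy classes of maps $R\to C(Y)$. Since $C(\Omega)$ is invertible, these correspond $E$-linearly to homotopy classes of maps $C(\Omega)\to C(Y\Omega)$.

Let $R_w$ be $R$ with its right action twisted by $w\in S_n$. The only cohomology of $C(\sigma_i^{\pm1})$ is $H^0\cong q^{\pm1}R_{s_i}$, and all these bimodules are free on each side. Hence $M=H^0(C(Y\Omega))$ is a tensor product of bimodules $B_i$ and $q^{\pm1}R_{s_i}$. Its element $1\otimes\dots\otimes1$ has degree $e+\ell-c$. Represent it by a homogeneous cocycle $\xi$.

Symmetric polynomials act equally on the two sides of each term of $C(Y\Omega)$. So $1\otimes1\mapsto\xi$ defines a chain map
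\[
B_{w_0}=q^{-\ell}R\otimes_{R^{S_n}}R\longrightarrow C(Y\Omega)
\]
of degree $e+2\ell-c$. The complex $C(\Omega)$ lies in degrees $\ge0$, and its term of degree $0$ has $B_{w_0}$ as a direct summand \cite{So}. Projection is therefore a chain map $C(\Omega)\to B_{w_0}$. Let $u$ be the composite. It has the stated degree.

Let $p$ have $n$ components. Replace each $B_i$ in $M$ by its quotient $R$ or $R_{s_i}$, according to $p$, ignoring shifts. As $p$ turns $Y$ into a pure braid, this gives a map $M\to R_{w_0}$ sending $1\otimes\dots\otimes1$ to $1$. The target is free of rank one over $E/\fp_p$. Consider the composite induced by $u$:
\[
R_{w_0}\cong H^0(C(\Omega))\longrightarrow B_{w_0}\longrightarrow M\longrightarrow R_{w_0}.
\]
Over the fraction field of $R$, the degree $0$ term of $C(\Omega)$ splits into twisted bimodules. The one for $w_0$ occurs once, and lies in $B_{w_0}$. The first arrow is an isomorphism onto it, and the surjection $B_{w_0}\to R_{w_0}$ is an isomorphism on it. So the composite is nonzero. If $fu=0$, then $f$ kills this composite, and so $f\in\fp_p$.
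\end{proof}

\section{Fronts and standard tangles}\label{s:fronts}

This section is a homological counterpart of the skein induction in \cite{Ru}.

Number strands from the top. A \emph{generalized front} is an oriented word, read from left to right, in the following letters at positions $k,k+1$:
\begin{itemize}
\item left cusps $\lc_k$ and right cusps $\rc_k$;
\item Legendrian crossings $\sigma_k$, in which the descending strand is in front;
\item \emph{only between strands of equal sign}, the opposite crossing $\sigma_k^{-1}$ and the vertex $\theta_k$.
\end{itemize}
An even $\sigma_k$ is a positive crossing, and an odd one is negative. Write $\tau_k$ for the negative crossing. Thus $\tau_k=\sigma_k$ for opposite signs, and $\tau_k=\sigma_k^{-1}$ for equal signs. Define $\tb$ to be the writhe minus the number of right cusps. For closed $D$, put
\[
\cF(D)=\cH_{\tb(D)}(D).
\]

\begin{lemma}\label{l:bound}
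For a closed generalized front $D$, we have $\cH_s(D)=0$ when $s<\tb(D)$.
\end{lemma}

\begin{proof}
By \eqref{e:T2} and \eqref{e:T1} we may assume that $D$ is Legendrian. The rotation $(x,y,z)\mapsto(x,-y,-z)$ preserves $\tb$ and negates the rotation number. So we may assume that the positive transverse push-off has self-linking number at least $\tb(D)$. By \cite{Ben} it is a closed braid with $e-N\ge\tb(D)$. Then $s<\tb(D)$ forces $j<0$.
\end{proof}

A \emph{left tangle} is a generalized front with endpoints only on its right. Write $A\approx A'$ if $\cF(AU)\cong\cF(A'U)$ as bigraded vector spaces for every generalized front $U$ closing them up. Write $A\approx0$ if $\cF(AU)=0$ for every such $U$. Both relations persist when letters are appended. We have three rules.

\smallskip\noindent\textbf{(R1)} Suppose $A$ and $A'$ are smoothly isotopic rel endpoints. If $\tb(A)=\tb(A')$, then $A\approx A'$. If $\tb(A)<\tb(A')$, then $A\approx0$ by Lemma~\ref{l:bound}.

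In particular, a left tangle containing a curl ($\lc_k\sigma_k$ or $\sigma_k\rc_k$) or a zigzag ($\lc_{k\pm1}\rc_k$) is $\approx0$. Distant letters commute, and we may make the replacements
\[
\lc_k\tau_{k+1}\leftrightarrow\lc_{k+1}\tau_k,\qquad
\sigma_k\sigma_{k+1}\rc_k\leftrightarrow\rc_{k+1},\qquad
\sigma_{k+1}\sigma_k\rc_{k+1}\leftrightarrow\rc_k .
\]

\noindent\textbf{(R2)} For equal signs: if $A\sigma_kW\approx0$ and $AW\approx0$, then $A\sigma_k^{-1}W\approx0$. This follows from (K2).

\smallskip\noindent\textbf{(R3)} For opposite signs: if $A\rc_k\approx0$, then $A\sigma_k^2\approx A$.

To see this, apply (K2) at the first crossing of $\sigma_k^2$ in $L_-=A\sigma_k^2U$, with $s=\tb(AU)-1$. The link $L_+$ is isotopic to $AU$. The link $L_0$ is isotopic to $A\rc_k\lc_kU$, whose $\tb$ is $s$. So $\cH_s(L_0)=0$, and the crossing change map is an isomorphism.

\subsection*{Matchings}
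A \emph{matching} $m$ consists of signs on $\{1,\dots,2n\}$ and a partition into pairs of opposite sign, called \emph{arcs}. The \emph{upper end} of an arc $(a,b)$ with $a<b$ is $a$, and the \emph{sign of the arc} is the sign of $a$. Two arcs are disjoint, nested or interlaced. Let $s_km$ be obtained by exchanging the points $k$ and $k+1$, together with their signs.

Call the position $k$ \emph{interlaced} if $k$ and $k+1$ lie on two interlaced arcs. If $(k,k+1)$ is not an arc, then $k$ is interlaced in exactly one of $m$ and $s_km$. Call $k$ a \emph{descent} if it is interlaced or if $(k,k+1)$ is an arc. To \emph{remove} the descent is to pass to $s_km$ in the first case, and to delete the arc in the second. If $(a,b)$ is an innermost arc, meaning that no arc is nested inside it, then $a$ and $b-1$ are descents.

A \emph{minimal word} is a left tangle in the letters $\lc_k,\tau_k$ in which no component crosses itself and any two cross at most once. Its components define a matching $m$. Its length is $n$ plus the number of interlaced pairs of arcs. The minimal words for $m\neq\emptyset$ are obtained as follows: remove a descent $k$, take a minimal word for the result, and append $\tau_k$ or $\lc_k$. In particular they exist.

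\begin{proposition}\label{p:std}
\leavevmode
\begin{enumerate}
\item[(a)] All minimal words for $m$ are equivalent under $\approx$. Denote any of them by $\Delta_m$.
\item[(b)] If $k,k+1$ have opposite signs and do not form an arc, then $\Delta_m\rc_k\approx0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both parts by induction on the length.

(a) By induction, the class of a minimal word depends only on the descent $k$ at which it ends. Call this class $[k]$. Let $k<k'$ be descents. We show $[k]=[k']$.

\emph{Case 1: $k'\ge k+2$, and the descents do not involve the same pair of arcs.} They can be removed in either order, and the two letters commute.

\emph{Case 2: $k'=k+1$.} Both positions are then interlaced. If $(k,k+2)$ is an arc, use $\lc_k\tau_{k+1}\leftrightarrow\lc_{k+1}\tau_k$. Otherwise the points $k,k+1,k+2$ lie on three arcs. Their other ends occur in the same cyclic order, so the arcs are pairwise interlaced. Relabel the three points $1,2,3$. We must show $A\tau_1\tau_2\tau_1\approx A\tau_2\tau_1\tau_2$, where $A$ is a shorter minimal word in which $1,2,3$ lie on distinct arcs.

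Unless the three signs alternate, this is a Reidemeister move. If they alternate, the words are $A\sigma_1\sigma_2^{-1}\sigma_1$ and $A\sigma_2\sigma_1^{-1}\sigma_2$. By induction $A\rc_1\approx0$ and $A\rc_2\approx0$. Hence $A\sigma_1^2\approx A$ by (R3). Now
\[
A\sigma_1\sigma_2\sigma_1\rc_2\approx A\sigma_1\rc_1\approx0,\qquad A\sigma_1^2\rc_2\approx A\rc_2\approx0,
\]
so $A\sigma_1\sigma_2^{-1}\sigma_1\rc_2\approx0$ by (R2). Using (R3), an identity in the braid group, and (R3) again, we get
\[
A\sigma_1\sigma_2^{-1}\sigma_1\approx A\sigma_1\sigma_2^{-1}\sigma_1\sigma_2^2\approx A\sigma_1^2\sigma_2\sigma_1^{-1}\sigma_2\approx A\sigma_2\sigma_1^{-1}\sigma_2 .
\]

\emph{Case 3: $k'\ge k+2$, and the arcs are $(k,k')$ and $(k+1,k'+1)$.} We find a third descent $k''$ that can be compared with both $k$ and $k'$ by Cases 1 and 2. If $k'=k+2$, take $k''=k+1$. If some arc lies strictly between $k+1$ and $k'$, take the upper end of an innermost such arc. Otherwise $k+2$ lies on a third arc, interlaced with $(k+1,k'+1)$, and we take $k''=k+1$.

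(b) If $k$ is a descent, we may end $\Delta_m$ with $\sigma_k$, and there is a curl. If there is a descent $j$ with $|j-k|\ge2$, end $\Delta_m$ at $j$, commute the last letter past $\rc_k$, and use induction.

In the remaining case all descents lie in $\{k-1,k+1\}$. Let $(a,b)$ be an innermost arc. If $b=a+1$, we may end $\Delta_m$ with $\lc_{k\pm1}$, and there is a zigzag. Otherwise $(a,b)=(k-1,k+2)$. Let $m'$ be obtained by deleting this arc, and put $A=\Delta_{m'}\lc_{k-1}$. Then
\[
\Delta_m\rc_k\approx A\tau_k\tau_{k+1}\rc_k .
\]
Exactly one of these two crossings is between strands of equal sign. Changing it gives
\[
A\sigma_k\sigma_{k+1}\rc_k\approx A\rc_{k+1}\approx\Delta_{m'}\rc_{k-1}\lc_{k-1}\approx0,
\]
by induction. Smoothing it gives either $A\sigma_k\rc_k$, which has a curl, or $A\sigma_{k+1}\rc_k\approx\Delta_{m'}\sigma_{k-1}\lc_{k-1}\rc_k$, which has a zigzag. Now apply (R2).
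\end{proof}

\begin{corollary}\label{c:moves}
\leavevmode
\begin{enumerate}
\item[(i)] For opposite signs, $\Delta_m\sigma_k\approx0$ if $(k,k+1)$ is an arc, and $\Delta_m\sigma_k\approx\Delta_{s_km}$ otherwise.
\item[(ii)] For equal signs, $\Delta_m\sigma_k\approx\Delta_{s_km}$ if $k$ is interlaced, and $\Delta_m\sigma_k^{-1}\approx\Delta_{s_km}$ otherwise.
\end{enumerate}
\end{corollary}

\begin{proof}
If $(k,k+1)$ is an arc, there is a curl. If $k$ is not a descent, then $\Delta_m\tau_k$ is minimal. If $k$ is interlaced, then $\Delta_m\sigma_k\approx\Delta_{s_km}\tau_k\sigma_k$. The last two letters cancel: by isotopy for equal signs, and by (R3) and Proposition~\ref{p:std}(b) for opposite signs.
\end{proof}

The rotation $(x,y,z)\mapsto(-x,-y,z)$ reverses words and exchanges left and right cusps. So the same statements hold for right tangles. Let $\Delta_m^*$ be a minimal right tangle whose endpoints have the signs and arcs of $m$.

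\begin{lemma}\label{l:pair}
Let $m,m'$ have $n$ arcs and the same signs. Then $\cF(\Delta_m\Delta^*_{m'})=0$ if $m\ne m'$. If $m=m'$, its Poincar\'e series is $\big(qt^{-1}/(1-q^2)\big)^n$.
\end{lemma}

\begin{proof}
Induct on the length of $\Delta^*_{m'}$. Suppose it begins with $\rc_k$. If $(k,k+1)$ is not an arc of $m$, use Proposition~\ref{p:std}(b). If it is, end $\Delta_m$ with $\lc_k$, so that an unknot splits off. By the K\"unneth formula and Lemma~\ref{l:bound}, this unknot contributes the factor $qt^{-1}\Q[x]$.

Otherwise $\Delta^*_{m'}=\tau_k\Delta^*_{s_km'}$, with $k$ interlaced in $m'$. Corollary~\ref{c:moves} and induction give the result, unless the signs are equal and $k$ is interlaced in $m$. In that case $m\ne s_km'$, so the smoothing $\Delta_m\Delta^*_{s_km'}$ has $\cF=0$ by induction. By (K2) we may then replace $\sigma_k^{-1}$ by $\sigma_k$, and Corollary~\ref{c:moves} applies.
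\end{proof}

\section{Flags in a $2$-periodic complex}\label{s:flags}

A matching $m$ defines a $\Z/2$-graded acyclic complex $(V,d)$. It has basis $e_1,\dots,e_{2n}$, graded by the signs, with $de_b=e_a$ and $de_a=0$ for each arc $(a,b)$, $a<b$. The torus $T=(\C^*)^n$ acts, each factor scaling both basis vectors of one arc.

By a \emph{flag} we mean a complete flag $F$ of graded $d$-invariant subspaces of $V$. By Barannikov's normal form \cite{Bar}, $F$ has an adapted homogeneous basis $f_1,\dots,f_{2n}$ in which $d$ is given by a matching, and this matching is unique. Call it the \emph{type} of $F$. The flags of a given type form one orbit of $\operatorname{Aut}(V,d)$.

\begin{lemma}\label{l:P1}
Let $F$ have type $m_1$. Consider the flags that agree with $F$ except possibly in dimension $k$.
\begin{enumerate}
\item[(i)] Suppose $k,k+1$ have opposite signs. If $(k,k+1)$ is an arc, then $F$ is the only such flag. Otherwise there is exactly one more, of type $s_km_1$.
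\item[(ii)] Suppose $k,k+1$ have equal signs. These flags form a $\mathbb P^1$, and their types are $m_1$ and $s_km_1$. Exactly one has $k$ interlaced. A one-parameter unipotent subgroup of $\operatorname{Aut}(V,d)$ fixes that flag and permutes the others simply transitively.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the plane $F_{k+1}/F_{k-1}$ has two graded lines, and $d$ is nonzero on this plane exactly when $(k,k+1)$ is an arc.

In (ii), $d$ vanishes on this plane. Exchanging $f_k$ and $f_{k+1}$ if necessary, assume that $k$ is interlaced in $m_1$. Send $f_{k+1}\mapsto f_{k+1}+\lambda f_k$. If $k,k+1$ are both upper ends or both lower ends, their partners $j,j'$ satisfy $j<j'$, and we also send $f_{j'}\mapsto f_{j'}+\lambda f_j$. Otherwise $k$ is an upper end and $k+1$ is a lower end, and no further change is needed. These maps commute with $d$ and have the stated properties.
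\end{proof}

Let $\beta$ be an oriented word of length $M$ in the letters $\sigma_k,\theta_k$. Let $m,m'$ be matchings with the signs of its left and right ends. Define $Z(m,\beta,m')$ to be the $T$-variety of sequences of flags $(F^0,\dots,F^M)$ in the complex of $m$ such that:
\begin{itemize}
\item $F^0$ is the standard flag, and $F^M$ has type $m'$;
\item if the $j$-th letter is at position $k$, then $F^{j-1}$ and $F^j$ agree except possibly in dimension $k$;
\item if the $j$-th letter is a crossing, then $F^{j-1}\ne F^j$.
\end{itemize}
The signs of $F^j$ are those of the strands after the $j$-th letter.

Call $\beta$ \emph{resolved} if it has no even crossings. Call a matching \emph{fully interlaced} if its arcs are $(i,n+i)$, $1\le i\le n$.

\emph{In the rest of this section and in Section~\ref{s:vertex}, $\beta$ is resolved and has $c$ vertices, and $m,m'$ are fully interlaced.} Put
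\[
D=\Delta_m\beta\Delta^*_{m'},\qquad Z=Z(m,\beta,m'),
\]
and let $E$ be the edge ring of $D$.

A \emph{path} $p$ is a sequence of matchings $m=m_0,m_1,\dots,m_M=m'$ with the following properties. If the $j$-th letter is $\sigma_k$, then $(k,k+1)$ is not an arc of $m_{j-1}$, and $m_j=s_km_{j-1}$. If it is $\theta_k$, then $m_j\in\{m_{j-1},s_km_{j-1}\}$. Let $\dim p$ be the number of letters $\theta_k$ after which $k$ is not interlaced.

A path gives a state of $D$, by smoothing the vertices where $m_j=m_{j-1}$. This state has $n$ components. Each has one left cusp and one right cusp. At every crossing or vertex, the two strands belong to different components.

\begin{proposition}\label{p:coh}
The variety $Z$ is projective, and $H_T^*(Z)\cong E/\bigcap_p\fp_p$, where $p$ runs over paths. The edge at position $i$ after the $j$-th letter corresponds to $c_1^T(F^j_i/F^j_{i-1})$. The group $H^w_T(Z)$ is pure of weight $w$, and the Hilbert series is
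\[
h(q)=(1-q^2)^{-n}\sum_pq^{2\dim p}.
\]
\end{proposition}

\begin{proof}
Let $Z_j$ be the variety of initial sequences $(F^0,\dots,F^j)$, with no condition on the last type. Divide it into cells according to the sequence of types. We apply Lemma~\ref{l:P1}.

At a vertex, $Z_j$ is the bundle $\mathbb P(F_{k+1}/F_{k-1})$ over $Z_{j-1}$. Over each cell, it is the union of a section, where $k$ is interlaced, and the complementary $\mathbb A^1$-bundle. At an odd crossing, $Z_j$ is isomorphic to the closed union of cells in $Z_{j-1}$ given by $dF_{k+1}\subset F_{k-1}$. Finally, $Z\subset Z_M$ is a closed union of cells, since full interlacing means that $dF_{n+i}\subset F_i$ for $0\le i\le n$.

Thus all these varieties are projective. They are filtered by closed subsets whose successive differences are iterated $\mathbb A^1$-bundles. The cells of $Z$ correspond to paths and have dimensions $\dim p$. An open union of cells has no odd compactly supported cohomology, so restriction to a closed union of cells is surjective on cohomology. With the projective bundle formula, this shows that $H^*(Z)$ is generated by the first Chern classes of the bundles $F^j_i/F^j_{i-1}$.

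Since $H^*(Z)$ is even, $H^*_T(Z)$ is free over $H_T^*(\mathrm{pt})=\Q[y_1,\dots,y_n]$. So it has Hilbert series $h$ and injects into $H^*_T(Z^T)$. It is generated by the equivariant Chern classes, which include the $y_a$ (take $j=0$). In particular it is pure.

The $T$-fixed flags are coordinate flags, so the fixed points of $Z$ correspond to paths. At the point $p$, the class $c_1^T(F^j_i/F^j_{i-1})$ restricts to $y_a$, where $a$ is the component of the state through that position. Hence this class depends only on the edge. The resulting surjection $E\to H^*_T(Z)$ has kernel $\bigcap_p\fp_p$.
\end{proof}

Following \cite[\S3]{HR}, let $o(m_1)$ be the number of pairs of arcs of a matching $m_1$ that are either nested with the same sign or disjoint with different signs. It vanishes for fully interlaced matchings. If $k$ is interlaced in $m_1$, then
\begin{equation}\label{e:o}
o(s_km_1)-o(m_1)=\begin{cases}1&\text{if the points $k,k+1$ have equal signs,}\\0&\text{otherwise.}\end{cases}
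\end{equation}
Indeed, exchanging two upper ends or two lower ends makes the two arcs nested, while exchanging an upper and a lower end makes them disjoint. No other pair changes its relative position.

\section{Resolved fronts}\label{s:vertex}

\begin{theorem}\label{t:vertex}
There is an isomorphism of bigraded $E$-modules
\[
\cF(D)\cong q^{n-c}\,t^{-n}H^*_T(Z).
\]
If $D_v$ is obtained by smoothing a set $v$ of vertices, then the smoothing map $\cF(D)\to q^{-|v|}\cF(D_v)$ is surjective.
\end{theorem}

\begin{proof}
\emph{Step 1: an upper bound.} Write $|\cdot|$ for the Poincar\'e series at $t=1$. Inequalities are coefficientwise. For a matching $m_1$, Corollary~\ref{c:moves}(ii) gives
\[
|\cF(\Delta_{m_1}\theta_kU)|\le|\cF(\Delta_{s_km_1}U)|+q^{\pm1}|\cF(\Delta_{m_1}U)|.
\]
If $k$ is interlaced in $m_1$, this uses \eqref{e:T1} and the exponent is $-1$. Otherwise it uses \eqref{e:T2} and the exponent is $+1$. Apply this inequality and Corollary~\ref{c:moves}(i) to the letters of $\beta$ from left to right, and finish with Lemma~\ref{l:pair}. Only paths survive.

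For a path, classify the vertices by whether their position is interlaced (I) or not (N), before and after the vertex. Let $c_{II},c_{IN},c_{NI},c_{NN}$ be the four counts. The path contributes $q^{c_{NN}-c_{II}}q^n(1-q^2)^{-n}$. By \eqref{e:o} we have $c_{IN}-c_{NI}=o(m')-o(m)=0$. Since $\dim p=c_{IN}+c_{NN}$, it follows that $c_{NN}-c_{II}=2\dim p-c$. Therefore
\begin{equation}\label{e:upper}
|\cF(D)|\le q^{n-c}h(q).
\end{equation}
If there is no path, then $Z$ is empty and $\cF(D)=0$. The same holds for every $D_v$, and we are done. So assume that there is a path. Signs of arcs are preserved along it, so $m$ and $m'$ have the same number $\kappa$ of positive arcs.

\smallskip
\emph{Step 2: changing crossings to get a braid.} We first choose $\Delta_m$ so that the $+$ strand is in front at every odd crossing. To do so we may remove odd descents only when their signs are $(-,+)$.

Sort the first $n$ points into the order $+\dots+-\dots-$ by exchanges of this kind, and then sort the last $n$ points likewise. The points $i$ and $n+i$ of $m$ have opposite signs. Hence each pair of arcs of different signs is exchanged exactly once, and so it is interlaced when exchanged. Next reverse each of the two blocks among the first $n$ points. This exchanges each pair of arcs of the same sign once, at an even position. No interlaced pair remains, so we have the required minimal word.

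Choose $\Delta^*_{m'}$ in the same way. This is possible because the rotation exchanging left and right reverses both the signs and the front-to-back order.

Now change each odd crossing of $\beta$ at which the $-$ strand is in front. Call the resulting diagram $D'$. In $D'$ we can push all $+$ strands into a thin slab around $y=-1$ and all $-$ strands into a thin slab around $y=1$. Each cusp becomes a segment parallel to the $y$-axis that joins the slabs. All left cusps lie to the left of all right cusps. So $D'$ winds monotonically $n$ times around a line parallel to the $z$-axis. It is thus the closure of a singular braid $Y$ on $n$ strands.

\smallskip
\emph{Step 3: the exponent sum of $Y$ is $-n(n-1)$.} Choose a path. Resolve the vertices of $D'$ and of $Y$ according to its state, using a positive crossing where the state passes straight through. We get two diagrams of one $n$-component link. In neither diagram does a component cross itself, so both writhes equal twice the total linking number. The same number of crossings was added to each. Hence the exponent sum of $Y$ is the writhe of $D'$.

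The two minimal words contribute $-\binom n2$ each to this writhe. To handle $\beta$, count the pairs consisting of a $+$ strand above a $-$ strand. This number drops by one at each unchanged crossing, which is negative. It rises by one at each changed crossing, which is positive. At both ends of $\beta$ it equals $\kappa^2+\kappa(n-\kappa)$. So $\beta$ contributes zero.

\smallskip
\emph{Step 4: a lower bound.} By Lemma~\ref{l:class} and (K1), there is a class $u'\in\cH_{-n^2}(D')$ of degree $q^{n-c}t^{-n}$ with $\Ann(u')\subset\fp_p$ for all paths $p$. Note that $-n^2$ is the writhe of $D'$ minus $n$. The diagram $D$ is obtained from $D'$ by changing positive crossings to negative ones. So the crossing change maps send $u'$ to a class $u\in\cF(D)$ of the same degree.

The two strands at a changed crossing lie on different components of $p$. By (K3), each crossing change map is therefore injective after localization at $\fp_p$. Hence $\Ann(u)\subset\fp_p$ for every path. So $Eu$ surjects onto $q^{n-c}t^{-n}E/\bigcap_p\fp_p$. Proposition~\ref{p:coh} and \eqref{e:upper} now give
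\[
q^{n-c}h(q)\le|Eu|\le|\cF(D)|\le q^{n-c}h(q).
\]
Equality holds throughout. Thus $\cF(D)=Eu$ and $\Ann(u)=\bigcap_p\fp_p$, which proves the first assertion.

\smallskip
\emph{Step 5: smoothing.} If $D_v$ has no path, then $\cF(D_v)=0$. Otherwise, regard a path of $D_v$ as a path $p$ of $D$. By (K3) the smoothing map is injective after localization at $\fp_p$, so the image of $u$ is nonzero. By the first assertion for $D_v$, the module $q^{-|v|}\cF(D_v)$ is cyclic, with its generator in the degree of $u$. So the image of $u$ generates it.
\end{proof}

\section{Restoring the even crossings}

The next argument compares two cubes, in the manner of \cite{WW} and \cite{CGGS}.

\begin{theorem}\label{t:rank1}
Let $\beta$ be any word in the $\sigma_k,\theta_k$ on $2n$ strands, and let $c$ be its total number of even crossings and vertices. Suppose that $m,m'$ are both fully interlaced, or that both have arcs $(1,2),(3,4),\dots$. Then
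\[
\cP\big(\cF(\Delta_m\beta\Delta^*_{m'})\big)=q^{n-c}\,t^{-n}P_T\big(Z(m,\beta,m')\big).
\]
\end{theorem}

\begin{proof}
\emph{The fully interlaced case.} For a set $v$ of even crossings, let $\beta_v$ be obtained by deleting the crossings in $v$ and replacing the other even crossings by vertices. Put $D_v=\Delta_m\beta_v\Delta^*_{m'}$ and $Z_v=Z(m,\beta_v,m')$. Then $Z_v$ is the closed subvariety of $Z_\emptyset$ where $F^{j-1}=F^j$ for all $j\in v$. Consider the complex
\[
\mathcal K^i=\bigoplus_{|v|=i}H^*_T(Z_v),
\]
whose differential is the alternating sum of restriction maps. Let $t$ record $i$, and let $q$ record the degree in $H_T^*$.

The variety $Z(m,\beta,m')$ is the complement in $Z_\emptyset$ of the union of the $Z_{\{j\}}$. The Mayer--Vietoris spectral sequence for its $H^*_{T,c}$ is a spectral sequence of mixed Hodge structures, with first page $\mathcal K$. The row $H^w_T$ is pure of weight $w$. So the sequence degenerates at the second page, and
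\[
P_T(Z(m,\beta,m'))=\cP(H^*(\mathcal K)).
\]

On the other side, $C(\sigma_k)=[B_k\to q^{-1}R]$. So the complex computing $\cF(\Delta_m\beta\Delta^*_{m'})$ is filtered by $|v|$. The first page of the resulting spectral sequence is $\bigoplus_vt^{|v|}q^{-|v|}\cF(D_v)$, and its differential is the alternating sum of smoothing maps.

Fix a generator $u$ of $\cF(D_\emptyset)$. By Theorem~\ref{t:vertex} its image $u_v$ generates $q^{-|v|}\cF(D_v)$, and $u_v\mapsto1$ defines an isomorphism
\[
q^{-|v|}\cF(D_v)\cong q^{n-c}t^{-n}H^*_T(Z_v).
\]
Smoothing maps and restriction maps are linear over the edge ring of $D_\emptyset$, and both preserve these generators. Hence they correspond, and the first page is $q^{n-c}t^{-n}\mathcal K$. Every $\cF(D_v)$ lies in the single $t$-degree $-n$, so there are no further differentials. This proves the formula.

\smallskip
\emph{The plat case.} Let $m$ have arcs $(2i-1,2i)$. Let $\hat m$ be the fully interlaced matching whose arcs have the same signs, in the same order. We pass from $\hat m$ to $m$ by adjacent exchanges, moving the lower end of arc $i$ past the upper end of arc $j$ once for each $i<j$. Every exchange is at an interlaced position. Let $\gamma$ be the corresponding word in the $\sigma_k$.

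By Corollary~\ref{c:moves}, $\Delta_{\hat m}\gamma\approx\Delta_m$. By \eqref{e:o}, $\gamma$ has $o(m)$ even crossings. Symmetrically, there is a word $\gamma'$ with $o(m')$ even crossings such that $\gamma'\Delta^*_{\hat m'}\approx\Delta^*_{m'}$. We claim that
\begin{equation}\label{e:affine}
Z(\hat m,\gamma\beta\gamma',\hat m')\cong\mathbb A^{o(m)}\times Z(m,\beta,m'),
\end{equation}
where $T$ acts linearly on the first factor.

Remove the extra letters one at a time, from the outside, using Lemma~\ref{l:P1}. An odd crossing at either end changes nothing. At an even crossing on the right end, the last flag is the unique interlaced point of its $\mathbb P^1$, so the preceding flag determines it. At an even crossing on the left end, $F^0$ is the interlaced point. Apply to the whole sequence the unique element of the one-parameter group that moves $F^1$ to a coordinate flag. Since $T$ normalizes that group, this splits off an equivariant factor $\mathbb A^1$. This proves \eqref{e:affine}.

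If these varieties are empty, both sides of the formula vanish, by the first case. Otherwise $m$ and $m'$ have the same number $\kappa$ of positive arcs, so $o(m)=o(m')=\kappa(n-\kappa)$. The affine factor multiplies $P_T$ by $q^{2o(m)}$, while the extra letters increase $c$ by $2o(m)$. So the formula follows from the first case.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

\subsection{Equations for the representation variety}
We recall the matrix form of the DGA of a plat; see \cite{Siv}, \cite{HR} and \cite[\S7]{NRSSZ}. Let $\sigma_{k_1},\dots,\sigma_{k_M}$ be the crossings of $\Lambda$. We use block matrices with one block row and column for each strand, of size equal to its color. Let $d_0$ have identity blocks in positions $(2i-1,2i)$ and zeros elsewhere.

Let $a_j$ be the matrix assigned to the $j$-th crossing, with $a_j=0$ if that crossing is odd. Let $A_j$ be the identity matrix, except for $\left(\begin{smallmatrix}a_j&1\\1&0\end{smallmatrix}\right)$ in positions $k_j,k_j+1$. Put $d_j=A_j^{-1}d_{j-1}A_j$. After changing the signs of some generators, $\Rep_\br(\Lambda)$ is the variety of tuples $(a_j)$ such that
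\begin{equation}\label{e:rep}
\begin{aligned}
&(d_{j-1})_{k_j,k_j+1}=0&&\text{for each odd crossing }j,\\
&h_i:=(d_M)_{2i-1,2i}\ \text{ is invertible}&&\text{for }1\le i\le n.
\end{aligned}
\end{equation}

Here is the reason. When the earlier equations hold, the $(a,b)$ block of $d_j$ counts partial disks that start at a left cusp and end on the vertical segment between strands $a$ and $b$, just after crossing $j$. A corner at that crossing contributes $a_j$ or $-a_j$, according as it is on the lower or upper boundary of the disk. This agrees with the conventions of \cite{LR}, where these two quadrants have opposite orientation signs. The first line of \eqref{e:rep} is thus the vanishing of the differential of an odd crossing. The equation at the $i$-th right cusp says that the base point is sent to $\pm h_i^{\pm1}$. The equations at even crossings hold by parity.

\subsection{The cable}
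The cable $\Lambda^\br$ is again a plat, with $\nu$ right cusps and $\mu$ even crossings. A cusp of color $r$ becomes $r$ cusps and $\binom r2$ odd crossings. Just before the $i$-th cabled right cusp, insert a word $b_i$ in the letters $\theta_k$ into the upper group of strands. Call the result $D(b)$, and let $Z(b)$ be its variety of flags. Theorem~\ref{t:rank1} gives
\begin{equation}\label{e:cable}
\cP(\cF(D(b)))=q^{\nu-\mu}\,t^{-\nu}\,q^{-\sum|b_i|}P_T(Z(b)).
\end{equation}

We describe $Z(b)$ from left to right. At the cabled left cusps the flags are forced. After them, we may identify the differential with $d_0$, the flag with the standard flag $F^{\rm st}$, and $T$ with the diagonal torus of $G$.

A cabled even crossing is a reduced word for the exchange of two blocks. Its sequences of flags form a Schubert cell, parametrized by the matrix $a_j$. All these flags are $d$-invariant, because they vary within a subquotient of a single parity. At a cabled odd crossing there is just one sequence of graded flags, given by $a_j=0$. Its flags are $d$-invariant exactly when $(d_{j-1})_{k_j,k_j+1}=0$. In both cases, the flag after the $j$-th cabled crossing is $A_1\cdots A_jF^{\rm st}$.

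The word $b_i$ then varies the flag within block $2i-1$. These choices form the Bott--Samelson variety $BS(b_i)$. Recording the last flag gives a map $\pi_{b_i}\colon BS(b_i)\to\mathrm{Fl}_i$ to the flag variety of that block. Finally, the condition at the cabled right cusps is that the $l$-th point of block $2i-1$ be matched with the $l$-th point of block $2i$, for all $i$ and $l$. Equivalently, each $h_i$ is invertible and carries the standard flag of block $2i$ to the chosen flag of block $2i-1$.

Comparing with \eqref{e:rep}, we obtain a $T$-equivariant isomorphism
\begin{equation}\label{e:fibre}
Z(b)\cong\Rep_\br(\Lambda)\times_{\prod\mathrm{Fl}_i}\prod_iBS(b_i).
\end{equation}
The map $\varphi\colon\Rep_\br(\Lambda)\to\prod\mathrm{Fl}_i$ used here is given by the images of the standard flags under the $h_i$.

\subsection{Passing to $B_{w_0}$}
Let $C_w$ be the Kazhdan--Lusztig basis of the Hecke algebra of $S_r$ over $\Z[q^{\pm1}]$. For a word $b_i$, let $C_{b_i}$ be the corresponding product of generators $C_{s_k}$. Such products span the algebra. We claim that both sides of \eqref{e:cable} are values at $(C_{b_1},\dots,C_{b_n})$ of multilinear functions.

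For the left side, insert arbitrary Soergel bimodules at the $n$ sites, and take the Poincar\'e series of $\cH_{\tb(\Lambda^\br)}$. This is additive in each bimodule. The split Grothendieck group is the Hecke algebra, and $[B_{w_0}]=C_{w_0}$ \cite{So}. (On leftward strands the inserted word is rotated by $\pi$. This induces an anti-automorphism fixing $C_{w_0}$, so it does not affect the argument.)

For the right side, use \eqref{e:fibre} and proper base change. The decomposition theorem for Hodge modules \cite{Sai}, applied on the spaces $S\times^T(-)$, writes $R\pi_{b_i*}\Q$ as a sum of complexes $IC_w[-2l](-l)$. Here $IC_w$ restricts to $\Q$, in degree and weight $0$, on its Schubert cell. Give such a summand the monomial $q^{2l+\ell(w)-|b_i|}$. For fixed $w$, these monomials add up to the coefficient of $C_w$ in $C_{b_i}$. The operation $[-2l](-l)$ multiplies $P_T$ by $q^{2l}$. So the required multilinear function is
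\[
(C_{w_1},\dots,C_{w_n})\longmapsto q^{\nu-\mu}t^{-\nu}q^{-\sum\ell(w_i)}P_T\big(\Rep_\br(\Lambda);\varphi^*(\boxtimes_iIC_{w_i})\big),
\]
where $P_T$ is now taken with coefficients.

The two multilinear functions agree on a spanning set, so they are equal. Evaluate them at $(C_{w_0},\dots,C_{w_0})$.

On the left, we may use a braid presentation in which all the sites on one component are consecutive. Since $B_{w_0}\otimes B_{w_0}\cong[r]!\,B_{w_0}$, the value is $\prod_{i=1}^n[r_i]!\cdot\cP(\cH^\br(\Lambda))$.

On the right, $IC_{w_0}$ is the constant sheaf. By the Leray--Hirsch theorem for flag bundles, every $G$-variety $X$ satisfies
\[
P_T(X)=\prod_iq^{\binom{r_i}2}[r_i]!\cdot P_G(X).
\]
So the value is $\prod_{i=1}^n[r_i]!\cdot q^{\nu-\mu}t^{-\nu}P_G(\Rep_\br(\Lambda))$. Cancelling the factorials proves Theorem~\ref{t:main}.\qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c:top}]
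Let $H=GL_r$, embedded diagonally in $G=H^n$. The group $G$ acts transitively on the possible values of $n-1$ of the base points. The stabilizer of the identity values is $H$, and the fiber over them is $X=\Rep_r(K)$. So the variety with $n$ base points is $G\times^HX$.

By polar decomposition this space is $U(r)^n\times^{U(r)}(\mathfrak h^{n-1}\times X)$, where $\mathfrak h$ is the space of Hermitian matrices. The Thom isomorphism therefore identifies $H^*_{H,c}(X)$ with $H^*_{G,c}(G\times^HX)$. It is given by multiplication by a generator of $H_{G,c}^{(n-1)r^2}(G/H)\cong\Q$, so it respects weights up to the weight of this class.

This class restricts to a generator of the lowest nonzero group $H_c^*(H^{n-1})$. For $GL_r$ that group has degree $r^2$ and weight $r(r-1)$. Hence
\[
P_G(G\times^HX)=\big(q^{r(r-1)}t^r\big)^{n-1}P_H(X).
\]
Substituting $\nu=rn$ and $\mu=r^2c$ in Theorem~\ref{t:main} gives the first formula.

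For $r=1$ the action is trivial, so $P_H(X)=P(X)/(1-q^2)$. By Lemma~\ref{l:bound}, $\cH_{\tb(K)}(K)\cong\overline\cH_{\tb(K)+1}(K)\otimes qt^{-1}\Q[x]$. This gives the second formula.

The last assertion also holds for diagrams that are not plats. Indeed, a stable tame isomorphism of DGAs changes $X$ only by products with linear representations of $H$, which multiply $P_H$ by powers of $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:dual}]
By the symmetry theorem of Gorsky, Hogancamp and Mellit \cite{GHM}, written in our gradings, $\cP(\overline\cH_s(K))$ is invariant under $q\mapsto t/q$ for every knot and every $s$. Apply this to $q^{-\delta}P(\Aug(K))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exist}]
(1) If a variety $X$ is nonempty, then $H_c^*(X)\ne0$. Its lowest nonzero degree survives in the Leray spectral sequence converging to $H^*_{G,c}(X)$. So the first statement follows from Theorem~\ref{t:main}. By \cite{HR,Ru}, the following are equivalent: $\Lambda$ has a $2$-graded augmentation over $\C$; it has a $2$-graded normal ruling; the coefficient of $a^{-\tb(\Lambda)}$ in its HOMFLY-PT polynomial is nonzero. This gives the second statement.

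(2) Put $g=g_4(K)$. Let $s_N$ be the $\mathfrak{sl}_N$ concordance invariant of Lobb and Wu, normalized to be $1$ on the positive trefoil. It satisfies $\tb(K)+1\le2s_N(K)\le2g$ \cite{Wu2,LL}. So $s_N(K)=g$ for all $N\ge2$.

Reduced $\mathfrak{sl}_N$ homology is nonzero in quantum degree $2(N-1)s_N(K)$ \cite[\S2.1]{LL}. Here we use the sign conventions of \cite{Ras}. By \cite[Theorem~1]{Ras}, for large $N$ this homology is the finite dimensional space $\overline\cH(K)$, with the $q^i$ part of $\overline\cH_s$ placed in degree $i+Ns$.

Hence some nonzero summand has $i+Ns=2g(N-1)$ for infinitely many $N$. This forces $s=2g=\tb(K)+1$. Thus $\overline\cH_{\tb(K)+1}(K)\ne0$, and $\Aug(K)$ is nonempty by Corollary~\ref{c:top}. A ruling exists by \cite{HR}.
\end{proof}

\end{document}
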